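# Nonhomogeneous Einstein metrics on all complex projective spaces of dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hermitian metrics on $\mathbb{CP}^n$ which are invariant under a cohomogeneity one action of $\mathrm{Sp}_{m+1}\times \mathrm U_{n-2m-1}$. Each of these groups is shown to preserve an Einstein metric which is neither Kähler nor homogeneous. Hence $\mathbb{CP}^n$ carries at least $\lfloor n/2\rfloor-1$ nonhomogeneous Einstein metrics, no two of them homothetic. In particular, the Fubini–Study metric is never the only Einstein metric when $n\ge 3$.

## 1. Introduction

Fix integers $m\ge1$, $l\ge0$ and put $n=2m+2+l$. The splitting $\mathbb C^{n+1}=\mathbb H^{m+1}\oplus\mathbb C^{l+1}$ gives an action of $G=\mathrm{Sp}_{m+1}\times\mathrm U_{l+1}$ on $\mathbb{CP}^n$. Its regular orbits are hypersurfaces, and its singular orbits are the linear subspaces $\mathbb{CP}^{2m+1}$ and $\mathbb{CP}^l$. With the action of the semisimple part of $G$, this is a standard K-manifold in the sense of Podestà and Spiro [PS].

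K-manifolds have long been a source of nonhomogeneous Einstein metrics, both Kähler ([Sa], [KS], [GC], [PS]) and non-Kähler ([Ber], [WW]). The Kähler problem is now settled by Delcroix's criterion [De]. The Riemannian problem is far less understood, even on $\mathbb{CP}^n$.

In 1965 Berger asked whether $\mathbb{CP}^n$ has Einstein metrics other than the Fubini–Study metric (see [CR]). Ziller [Zi] showed that there is exactly one other homogeneous Einstein metric when $n\ge3$ is odd, and none when $n$ is even. The first nonhomogeneous examples were found recently by Cao-Labora and Rodríguez-Vázquez [CR]. As far as we know, such examples have been confined to low dimensions. We prove the following.

**Main Theorem.** *Let $n\ge4$ and $1\le m\le (n-2)/2$. Then $\mathbb{CP}^n$ carries a real analytic Einstein metric $g_m$, with positive Einstein constant, such that:*

1. *$g_m$ is invariant under $\mathrm{Sp}_{m+1}\times\mathrm U_{n-2m-1}$;*
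2. *$g_m$ is Hermitian, but not Kähler, for the standard complex structure;*
3. *$g_m$ is not homogeneous, and it is not isometric to a multiple of $g_{m'}$ for $m'\neq m$.*

Together with Ziller's metric on $\mathbb{CP}^3$, this answers Berger's question for every $n\geq 3$. It also shows that the number of Einstein metrics on $\mathbb{CP}^n$, up to homothety, tends to infinity with $n$. Ziller's metrics are Hermitian, while an Einstein Hermitian metric on $\mathbb{CP}^2$ is Kähler by LeBrun's classification [Le]. Therefore *$\mathbb{CP}^n$ has a non-Kähler Einstein Hermitian metric if and only if $n\ge3$.*

The proof is a shooting argument based on Ważewski's principle [Wa], and uses no numerical computation. We look for solutions along which three ratios of the metric coefficients are monotone. The key point is that a solution cannot touch the boundary of the region defined by this monotonicity without crossing it.

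The approximation of Einstein metrics by sine cones, used in Claim 7, goes back to Böhm [Bo]. Normalized variables like those of §3.3 are standard in the subject. For $l=0$, our equations were studied numerically in [HYI], and by Chi in the noncompact case [Ch1] and on $\mathbb{HP}^{m+1}\#\overline{\mathbb{HP}}{}^{m+1}$ [Ch2].

Section 2 describes the invariant metrics and their curvature. In Section 3 we solve the Einstein equation near $\mathbb{CP}^{2m+1}$ and give conditions under which a solution closes up smoothly along $\mathbb{CP}^l$ (Theorem 3.4). In Section 4 we find a solution satisfying these conditions and deduce the Main Theorem.

As for notation, $A\lesssim B$ means $A\le CB$ for a positive constant $C$, and $A\asymp B$ means $A\lesssim B\lesssim A$. When $l=0$, the quantities $f,z,P_z,\delta,\kappa$ defined below are to be omitted, together with all terms and conditions involving them.

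## 2. Fundamentals of the invariant metrics

### 2.1 The metrics and their extension to the singular orbits

Write the points of $\mathbb{CP}^n$ as $[u:v]$, with $u\in\mathbb C^{2m+2}$ and $v\in\mathbb C^{l+1}$. Let $\omega$ be the standard complex symplectic form of $\mathbb C^{2m+2}$. On the regular part, where $u\neq0$ and $v\ne0$, put $\rho=|v|/|u|$ and $\sigma=\log\rho$. Define a real 1-form $\theta$ and three symmetric tensors by

$$d\sigma+i\theta=\frac{\langle dv,v\rangle}{|v|^2}-\frac{\langle du,u\rangle}{|u|^2},$$

$$g_b=\frac{|\omega(u,du)|^2}{|u|^4},\qquad g_b+g_c=\frac{|u\wedge du|^2}{|u|^4},\qquad g_f=\frac{|v\wedge dv|^2}{|v|^4}.$$

Thus $g_b+g_c$ and $g_f$ are the Fubini–Study metrics of $\mathbb{CP}^{2m+1}$ and $\mathbb{CP}^l$, of holomorphic sectional curvature $4$. The tensors $g_b$ and $g_c$ are the vertical and horizontal parts for the twistor fibration $\mathbb{CP}^{2m+1}\to\mathbb{HP}^m$.

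For positive functions $a,b,c,f$ of $\sigma\in\mathbb R$, the metric

$$g=a^2(d\sigma^2+\theta^2)+b^2g_b+c^2g_c+f^2g_f\tag{2.1}$$

is $G$-invariant and Hermitian. We put

$$x=b^2/c^2,\qquad y=a^2/b^2,\qquad z=a^2/f^2 .$$

**Lemma 2.1.** *The metric (2.1) extends to a real analytic metric on $\mathbb{CP}^n$ if:*

1. *near $\rho=0$, the functions $a/\rho,\ f/\rho,\ b,\ c$ are positive analytic functions of $\rho^2$, and $z=1$ at $\rho=0$;*
2. *near $\rho=\inf\!ty$, the functions $\rho a,\ \rho b,\ \rho c,\ f$ are positive analytic functions of $\rho^{-2}$, and $x=y=1$ at $\rho=\infty$.*

*Proof.* The complement of $\mathbb{CP}^l$ is a Hermitian vector bundle over $\mathbb{CP}^{2m+1}$ with norm $\rho$. The vertical part of its connection metric is $\rho^2(d\sigma^2+\theta^2+g_f)$. The tensor $\rho^4g_f=|v\wedge dv|^2/|u|^4$ is analytic and vanishes on the zero section. Under (1), the function $(f^2-a^2)/\rho^4$ is analytic, so $g$ extends over $\mathbb{CP}^{2m+1}$. The other orbit is treated in the same way, using $\rho^{-2}(d\sigma^2+\theta^2+g_b+g_c)$, $\rho^{-4}g_b$ and $\rho^{-4}g_c$. ∎

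### 2.2 The Ricci tensor

Let $t$ be the distance from $\mathbb{CP}^{2m+1}$, so that $dt=a\,d\sigma$. A prime denotes $d/dt$. The regular orbits have dimension $N=4m+3+2l$. They are circle bundles over $\mathbb{CP}^{2m+1}\times\mathbb{CP}^l$ with connection form $\theta$. By O'Neill's formulas ([Be], Ch. 9), their Ricci eigenvalues are

$$\begin{aligned}r_a&=\frac{(2+4mx^2)y}{b^2}+\frac{2lz}{f^2},& r_b&=\frac{4-2y+4mx^2}{b^2},\\ r_c&=\frac{x(4m+8-4x-2xy)}{b^2},& r_f&=\frac{2l+2-2z}{f^2},\end{aligned}\tag{2.2}$$

with multiplicities $(d_a,d_b,d_c,d_f)=(1,2,4m,2l)$. Their scalar curvature is

$$S=\frac{8-2y+4mx(4m+8-2x-xy)}{b^2}+\frac{2l(2l+2-z)}{f^2}.\tag{2.3}$$

Put $L_a=a'/a,\dots,L_f=f'/f$. Let $V$ be a constant multiple of $ab^2c^{4m}f^{2l}$, and set $H=V'/V$ and $|L|^2=\sum d_iL_i^2$.

By $G$-invariance, the only possible off-diagonal component of the Ricci tensor of $g$ is a multiple of $dt\,\theta$. It vanishes, because complex conjugation is an isometry reversing $\theta$. Hence (see [EW]) the equation $\mathrm{Ric}(g)=\Lambda g$ is equivalent to

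$$(VL_i)'=V(r_i-\Lambda),\qquad i=a,b,c,f,\tag{2.4}$$

$$H^2-|L|^2=S-(N-1)\Lambda .\tag{2.5}$$

These equations imply $H'=-|L|^2-\Lambda$.

## 3. The Einstein equation

### 3.1 The equations for the ratios

Let $P_x=L_b-L_c$, $P_y=L_a-L_b$ and $P_z=L_f-L_a$, so that

$$x'=2xP_x,\qquad y'=2yP_y,\qquad z'=-2zP_z .$$

From (2.2) and (2.4) we get

$$(VP_x)'=V\,\frac{(1-x)B}{b^2},\qquad B=4-4(m+1)x-2y(1+x),\tag{3.1}$$

$$(VP_y)'=V\Big(\frac{2lz}{f^2}-\frac{(1-y)(4+4mx^2)}{b^2}\Big),\tag{3.2}$$

$$(VP_z)'=V\Big(\frac{(2l+2)(1-z)}{f^2}-\frac{(2+4mx^2)y}{b^2}\Big),\tag{3.3}$$

$$\big(V(P_y+P_z)\big)'=V\,\frac{\Gamma}{a^2},\qquad \Gamma=z(2l+2-2z)-y(4-2y+4mx^2).\tag{3.4}$$

We call a solution *monotone* on an interval $(0,t_1)$ if $P_x,P_y,P_z>0$ and $x,y<1$ there. On such an interval, provided $0<z\le1$ and $y>0$, both $B$ and $\Gamma$ are strictly decreasing.

### 3.2 The solutions issuing from $\mathbb{CP}^{2m+1}$

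Our parameter space is

$$\mathcal P=\Big\{p=(x_0,\gamma,\kappa,\Lambda):\ 0\le x_0\le\tfrac1{m+1},\ \ \gamma,\kappa,\Lambda\ge0,\ \ \gamma+\kappa+\Lambda=1\Big\}.$$

Write

$$a=\rho e^{\alpha},\quad f=ae^{\delta},\quad b=\gamma^{-1/2}e^{\beta},\quad c=(\gamma x_0)^{-1/2}e^{\chi},\quad V=af^{2l}e^{2\beta+4m\chi}.$$

The equations involve $b$ and $c$ only through $L_b=\beta'$, $L_c=\chi'$, $b^{-2}=\gamma e^{-2\beta}$ and $x=x_0e^{2\beta-2\chi}$. So they also make sense when $\gamma=0$ or $x_0=0$.

**Proposition 3.1.** *For each $p\in\mathcal P$ there is a unique solution of (2.4)–(2.5) near $\rho=0$ such that $\alpha,\beta,\chi,\delta$ are convergent power series in $\rho^2$ without constant term, and $\delta=\kappa\rho^2+O(\rho^4)$. It depends analytically on $p$, and*

$$P_x=\frac{2\gamma(1-x_0)(1-(m+1)x_0)}{l+1}\,t+O(t^3),\qquad P_y=\frac1t+O(t),\qquad P_z=2\kappa t+O(t^3).\tag{3.5}$$

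*Suppose $\gamma>0$. Then for small $t>0$ we have $P_x<0$ if $x_0=1/(m+1)$, and $P_z<0$ if $\kappa=0$.*

*Proof.* With $w=\log(V/a)$, the system (2.4) reads

$$\beta_{\sigma\sigma}+w_\sigma\beta_\sigma=a^2(r_b-\Lambda),\qquad \chi_{\sigma\sigma}+w_\sigma\chi_\sigma=a^2(r_c-\Lambda),$$

$$\delta_{\sigma\sigma}+w_\sigma\delta_\sigma=(2l+2)z(1-z)-(2+4mx^2)y^2,\qquad z=e^{-2\delta},$$

$$\alpha_{\sigma\sigma}+w_\sigma(1+\alpha_\sigma)=2lz^2+(2+4mx^2)y^2-\Lambda a^2 .$$

It has a regular singular point at $\rho=0$, with triangular linear part. The indicial polynomials are $\lambda(\lambda+2l)$ for $\beta$ and $\chi$, $(\lambda-2)(\lambda+2l+2)$ for $\delta$, and $\lambda(\lambda+4l)$ for $\alpha$.

The equation for $\delta$ has no forcing term of order $\rho^2$. So $\kappa$ is free, and all the other coefficients are determined. If we subtract the terms of order $\rho^2$ and divide by $\rho^2$, no positive indicial root remains. The Briot–Bouquet theorem then gives convergence and analytic dependence on $p$.

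Since $S'=-2\sum d_ir_iL_i$, the system (2.4) implies that $V^2\big(H^2-|L|^2-S+(N-1)\Lambda\big)$ is constant. It tends to $0$ as $\rho\to0$, so (2.5) holds.

The expansions (3.5) follow from (3.1) and the form of the solution. If $x_0=1/(m+1)$, then $B=-2\gamma(1+x_0)t^2+O(t^4)$. If $\kappa=0$, then $\delta=-(2+4mx_0^2)\gamma^2\rho^4/(4l+12)+O(\rho^6)$. ∎

From now on, a *solution* is the maximal extension of one of these.

### 3.3 Normalized variables

Throughout this subsection we consider a solution on an initial interval where $x,y,z\in[0,1]$. Put

$$\Theta=(H^2+N\Lambda)^{1/2},\quad D=V\Theta,\quad h=\frac H\Theta,\quad s=\frac S{\Theta^2},\quad k=\frac{b^{-2}+f^{-2}}{\Theta^2}.$$

By (2.5), $\Theta^2=S+|L|^2+\Lambda$. By (2.2) and (2.3), $s\asymp k$ and $|r_i|\lesssim k\Theta^2$. Moreover

$$1-s=\frac1N+\Theta^{-2}\sum d_i\Big(L_i-\frac HN\Big)^2\ \ge\ \frac1N.\tag{3.6}$$

Define $\tau$ by $d\tau=\Theta\,dt$, with $\tau=0$ at a small value of $t$ independent of $p$. A dot denotes $d/d\tau$. Direct computation gives

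$$\dot h=-(1-h^2)(1-s),\qquad \dot D=hsD,\qquad \Big(\frac{L_i}\Theta\Big)^{\boldsymbol\cdot}=\frac{r_i-\Lambda}{\Theta^2}-hs\frac{L_i}\Theta,\tag{3.7}$$

$$\big(\log (b\Theta)^{-2}\big)^{\boldsymbol\cdot}=2h(1-s)-2L_b/\Theta,\tag{3.8}$$

and likewise with $f$ in place of $b$.

Thus $x,y,z$, $L_i/\Theta$, $(b\Theta)^{-2}$ and $(f\Theta)^{-2}$ are bounded and satisfy a polynomial autonomous system. All their $\tau$-derivatives are therefore bounded. As long as $x,y,z\in[0,1]$, the solution cannot cease to exist at a finite value of $\tau$. If $\Lambda=0$, then $h\equiv1$. If $\Lambda>0$, then $h$ is decreasing, and tends to $-1$ if $\tau\to\infty$.

**Lemma 3.2.** *There are constants $\varepsilon_0,C_0>0$, depending only on $m$ and $l$, with the following properties. Here $P$ denotes any one of $P_x,P_y,P_z$.*

1. *Suppose that at some time*
$$h<9/10,\qquad k<\varepsilon_0,\qquad P>C_0k\Theta.\tag{3.9}$$
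*Then $P$ remains positive as long as $x,y,z\in[0,1]$.*
2. *Suppose that $\Lambda>0$, that $x,y,z\in[0,1]$ for all $\tau$, and that $VP$ is positive and nondecreasing. Then (3.9) holds at some time.*
3. *Let $l\ge1$. Then $k\ge\varepsilon_0$ wherever $h\ge9/10$, and $D(t)\le\int_0^tVS\,dt$ everywhere. On $\{h\ge-1+\eta\}$ we have $k\gtrsim1$ and $\int_0^tVS\,dt\lesssim D(t)$, with constants depending on $\eta>0$.*

*Proof.* We have $|L_b|,|L_f|\le\Theta/\sqrt2$. So, wherever $s\le1/10$, equation (3.8) gives

$$\dot k\le -k/5\quad\text{if } h\le-9/10,\qquad\qquad \dot k\ge k/5\quad\text{if } h\ge9/10.\tag{3.10}$$

By (3.6) and (3.7), $h$ crosses any compact subinterval of $(-1,1)$ in a bounded $\tau$-time. During this time $k$ and $D$ change by bounded factors.

(1) Let (3.9) hold at $\tau_0$. If $\varepsilon_0$ is small, the preceding remarks give $k(\tau)\lesssim k(\tau_0)e^{-(\tau-\tau_0)/5}$, and hence $D(\tau)\lesssim D(\tau_0)$, for $\tau\ge\tau_0$. Since $|(VP)^{\boldsymbol\cdot}|\lesssim kD$, the total subsequent change of $VP$ is at most $C_0k(\tau_0)D(\tau_0)$, for a suitable $C_0$.

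(2) Since $VP\le2D$, the function $D$ is bounded below for $\tau\ge 0$. As $h\to-1$, (3.7) shows that $D$ is bounded above and that $\int_0^\infty s\,d\tau<\infty$. So $P/\Theta=VP/D$ is bounded below, while $\liminf k=0$.

(3) As $t\to0$, we have $D\to0$ and $k\to(2l+1)^{-2}$. If $k$ were small at a time when $h\ge9/10$, then by (3.10) it would be smaller at all earlier times, which is impossible. The lower bound for $k$ on $\{h\ge-1+\eta\}$ follows. The other assertions follow from $D'=hVS$, since the set $\{-1+\eta\le h\le 9/10\}$ has bounded $\tau$-length. ∎

**Definition 3.3.** We say that $P$ is *locked* at a time when (3.9) holds.

This is an open condition on the parameters.

### 3.4 A differential problem whose solutions give Einstein metrics

**Theorem 3.4.** *Let $x_0,\gamma,\Lambda>0$. Suppose that the solution is monotone on its whole interval of existence and, if $l\ge1$, that $P_z$ is never locked. Then (2.1) extends to a real analytic Einstein metric on $\mathbb{CP}^n$.*

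*Proof.* We first determine the limits as $\tau\to\infty$. We use repeatedly that if a function converges and has bounded second derivative, then its derivative tends to $0$.

The functions $x,y$ increase to positive limits, so $P_x/\Theta$ and $P_y/\Theta$ tend to $0$. Suppose that $k\to0$ along a sequence of times. If $l=0$, this contradicts (3.6). If $l\ge1$, then (3.6) gives $P_z\gtrsim\Theta$ along the sequence, so $P_z$ becomes locked, which is excluded.

Hence $k\gtrsim1$. Since $b^2/f^2=z/y$ decreases, we also have $(b\Theta)^{-2}\gtrsim 1$. By (3.7), $\dot D/D$ is eventually bounded above by a negative constant. In particular $D\to0$, and $VL_i\to0$ for every $i$.

The derivatives of $P_x/\Theta$ and $P_y/\Theta$ tend to $0$. So (3.1), (3.2) and (3.7) give

$$(1-x)B\to0,\qquad 2lz^2/y-(1-y)(4+4mx^2)\to0.\tag{3.11}$$

The positive function $VP_x$ tends to $0$, so the decreasing function $B$ has a negative limit. Therefore $x\to1$.

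If $l\ge1$, the same argument applied to (3.4) shows that $\Gamma$ has a negative limit. If $z$ had a positive limit, then $(P_y+P_z)/\Theta$ and its derivative would tend to $0$, forcing $\Gamma\to0$. Thus $z\to0$. In all cases, (3.11) now gives $y\to1$.

Next, $\Lambda/\Theta^2=(1-h^2)/N\to0$, and $r_f/\Theta^2\lesssim z/y\to0$. The identity

$$VL_f=-\int_\tau^\infty D\,\Theta^{-2}(r_f-\Lambda)\,d\tau$$

and the decay of $D$ give $L_f/\Theta\to0$. Put $M=4m+3$. Then $L_a/\Theta$, $L_b/\Theta$ and $L_c/\Theta$ tend to $-1/M$, and $s\to1-1/M$. By (2.3), $a^2S\to M(M-1)$. We conclude that

$$a\Theta\to M,\qquad a'\to-1,\qquad \sigma\to\infty .$$

We now prove smoothness. Put $X=\log x$, $Y=\log y$, $E=aL_f$ and $Q=\Lambda a^2$. The vector

$$\xi=(X,X_\sigma,Y,Y_\sigma,E,z,Q)$$

tends to $0$. Near $\xi=0$ and $a'=-1$, equation (2.5) determines $a'$ as an analytic function of $\xi$. So $\xi$ satisfies an analytic autonomous system, which up to terms of second order is

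$$X_{\sigma\sigma}=(4m+2)X_\sigma+(8m+8)X,\qquad Y_{\sigma\sigma}=(4m+2)Y_\sigma+(8m+8)Y,$$

$$E_\sigma=(4m+2)E+(2l+2)z-Q,\qquad z_\sigma=-2z,\qquad Q_\sigma=-2Q .$$

The origin is a hyperbolic equilibrium. Its only negative eigenvalue is $-2$, and this eigenvalue is semisimple.

The stable manifold is analytic. By Poincaré's linearization theorem (see [IY]), the flow on it is analytically conjugate to multiplication by $e^{-2\sigma}$. Hence $\xi$ is a convergent power series in $\rho^{-2}$ without constant term. The same is then true of $(\log\rho a)_\sigma=1+a'$ and of $(\log f)_\sigma=E$.

This gives condition (2) of Lemma 2.1, and Proposition 3.1 gives condition (1). ∎

## 4. New examples of Einstein metrics

**Theorem 4.1.** *For all $m\ge1$ and $l\ge0$ there is a parameter $p\in\mathcal P$ satisfying the hypotheses of Theorem 3.4.*

The topological step of the proof is the following lemma.

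**Lemma 4.2.** *Let $A_i^\pm$, $1\le i\le q$, be closed subsets of the cube $[-1,1]^q$, with coordinates $\zeta_i$. Suppose that $A_i^+\cap A_i^-=\emptyset$ and that $A_i^\pm$ misses the face $\{\zeta_i=\mp1\}$. Then these sets do not cover the cube.*

*Proof.* Choose continuous functions $\varphi_i$ equal to $\pm1$ on $A_i^\pm\cup\{\zeta_i=\pm1\}$. By the Poincaré–Miranda theorem they have a common zero. ∎

*Proof of Theorem 4.1.* Let $\mathcal N$ be the set of parameters with $\gamma>0$ whose solution is monotone on its whole interval of existence. Let $\mathcal E=\{\gamma>0\}\setminus\mathcal N$.

For $p\in\mathcal E$, let $(0,t_*)$ be the maximal interval of monotonicity. We define five subsets of $\mathcal E$ according to what happens at $t_*$:

$$\mathcal X^-:\ P_x=0,\qquad \mathcal X^+:\ x=1,\qquad \mathcal Y^-:\ P_y=0,\qquad \mathcal Y^+:\ y=1,\qquad \mathcal Z^-:\ P_z=0 .$$

By Proposition 3.1, $t_*=0$ exactly when $x_0=1/(m+1)$ or $\kappa=0$. We put these parameters in $\mathcal X^-$ and $\mathcal Z^-$ respectively. The five sets cover $\mathcal E$.

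We proceed through a series of claims. The first concerns the topology of these sets, and the others locate them near the boundary of $\mathcal P$.

**Claim 1.** *The set $\mathcal E$ is open, the five sets are closed in $\mathcal E$, and $\mathcal X^+\cap\mathcal X^-=\mathcal Y^+\cap\mathcal Y^-=\emptyset$. If $p\in\mathcal X^-$, then $x(t_*)>1/(2m+3)$.*

We show that immediately after $t_*$, one of the inequalities $P_x,P_y,P_z\ge0$, $x,y\le1$ fails. For $t_*=0$ this is in Proposition 3.1, so assume $t_*>0$.

The conditions $x=1$, $P_x=0$ define an invariant set of (3.1), so they cannot both hold at $t_*$. Thus $x$ crosses $1$ if $p\in\mathcal X^+$. If $p\in\mathcal X^-$, then the decreasing function $B$ is negative at $t_*$, by (3.1). So $P_x$ changes sign. Also $x(t_*)>1/(2m+3)$, since $B\ge2-(4m+6)x$.

If $l=0$, then $y=1$, $P_y=0$ is also an invariant set, and (3.2) settles the cases $\mathcal Y^\pm$.

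Let $l\ge1$, and put

$$T=\frac{2lz^2}y,\qquad U=(2+4mx^2)y,\qquad W=\frac{(2l+2)z(1-z)}y,$$

$$F_y=\frac{b^2(VP_y)'}V=T-(1-y)(4+4mx^2),\qquad F_z=\frac{b^2(VP_z)'}V=W-U .$$

Differentiate, and use $P_x,P_y,P_z\ge0$, $y(4+4mx^2)\le2U$ and $(2l+2)z^2/y\le2T$. On $(0,t_*]$ we obtain

$$F_y'\le-(2T-4U)P_y-4TP_z,\qquad F_z'\le-2(U+W)P_y-(2W-4T)P_z .\tag{4.1}$$

Suppose $P_y(t_*)=0$. Then $F_y(t_*)\le0$, so $y(t_*)<1$. In particular, $y$ crosses $1$ if $p\in\mathcal Y^+$. If $F_y(t_*)<0$, then $P_y$ changes sign. If $F_y(t_*)=0$, then $F_y'(t_*)\ge0$, because $VP_y$ is positive before $t_*$. By (4.1), this forces $P_z(t_*)=0$.

In the same way, if $P_z(t_*)=0$, then either $P_z$ changes sign or $P_y(t_*)=0$. Finally, if $P_y$ and $P_z$ both vanish at $t_*$, then $\Gamma(t_*)<0$ by (3.4), and $P_y+P_z$ changes sign.

Together with (3.5), this shows that $\mathcal E$ is open and that $t_*$ is continuous on it. Closedness of the five sets follows; at points where $t_*=0$, use (3.5) once more.

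**Claim 2.** *A parameter with $\gamma=0$ and $\Lambda>0$ has a neighborhood which misses $\mathcal Y^-$. If moreover $\kappa>0$, it has a neighborhood which misses $\mathcal Z^-$.*

Here $b^{-2}\equiv0$, $y\equiv0$ and $x\equiv x_0$. By (3.3), $z\equiv1$ if $\kappa=0$, while $VP_z$ is positive and increasing if $\kappa>0$. By (3.2), $VP_y$ is positive and nondecreasing.

So, by Lemma 3.2(2), $P_y$ is positive up to some time at which it is locked. The same holds for $P_z$ if $\kappa>0$. These properties persist for nearby parameters, and Lemma 3.2(1) gives the claim.

**Claim 3.** *If $l=0$, every parameter with $\Lambda=0$ lies in $\mathcal E\setminus\mathcal Y^+$.*

While the solution is monotone, $r_b,r_c\ge0$, and hence $L_b,L_c\ge0$. The function $R=aP_y/(1-y)$ tends to $1$ as $t\to0$. By (3.2),

$$R'=-(2L_b+4mL_c)R-\frac{\sqrt y}{b}\,(4+4mx^2-2R^2).$$

Therefore $R\le1$, which excludes $\mathcal Y^+$, and $R'\le-2\sqrt y/b$.

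Since $H\ge2L_b$, equation (2.4) gives $bb''\le b^2r_b-(b')^2$, so $b'$ is bounded. If the parameter were in $\mathcal N$, then $t$ would range over $(0,\infty)$, because $\Theta=H$ decreases. Then $\int^\infty dt/b=\infty$, and $R$ would become negative, a contradiction.

**Claim 4.** *If $l\ge1$, the segment $\{\gamma=\Lambda=0\}$ has a neighborhood $\mathcal U$ which misses $\mathcal Z^-$. Every parameter in $\mathcal U$ with $\gamma>0$ and $\Lambda=0$ lies in $\mathcal E\setminus\mathcal Y^+$.*

Put

$$I=\int_0^t\frac V{f^2}\,dt,\qquad I_z=\int_0^t\frac{zV}{f^2}\,dt,\qquad J=\int_0^t\frac V{b^2}\,dt .$$

On the segment we have $J=0$ and $h=1$. By Lemma 3.2(3) and (3.7), $I\asymp D\to\infty$. For $\tau\ge0$, equation (3.3) gives $VP_z=(2l+2)(I-I_z)\gtrsim D$. Hence $z\to0$ and $I_z/I\to0$.

Given a small $\varepsilon>0$, we may therefore choose $t_0$ and $\mathcal U$ so that, for parameters in $\mathcal U$:

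- $P_z>0$ and $y<1/2$ on $(0,t_0]$;
- $z<\varepsilon$ and $I_z<\varepsilon I$ at $t_0$.

We need only consider solutions which are still monotone after $t_0$. For these, $z<\varepsilon$ and $I_z<\varepsilon I$ persist. As long as $y\le1/2$, the inequality $P_y\ge0$ and (3.2) give $J\le l\varepsilon I$. For small $\varepsilon$, (3.3) and Lemma 3.2(3) then give

$$2D\ge VP_z\ge I\gtrsim D,\tag{4.2}$$

with a constant independent of $\varepsilon$.

Suppose that $y$ reaches $1/2$. We have $J=\int D(b\Theta)^{-2}d\tau$, and the integrand has bounded logarithmic derivative. So at that time

$$(b\Theta)^{-2}\lesssim J/D\lesssim\varepsilon .$$

Also $f^{-2}=(z/y)b^{-2}\le b^{-2}$, so $k\lesssim\varepsilon$. For small $\varepsilon$, Lemma 3.2(3) forces $h<9/10$, and then $P_z$ is locked by (4.2). So the parameter is not in $\mathcal Z^-$, whether or not $y$ reaches $1/2$.

If $\Lambda=0$, then $h\equiv1$, so $y$ never reaches $1/2$. If such a parameter were in $\mathcal N$, then (4.2) would give $z\to0$ and $I\to\infty$. Since $f^2/b^2=y/z\to\infty$, we would get $J/I\to\infty$, contradicting $J\le l\varepsilon I$.

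**Claim 5.** *Let $l\ge1$, and let $p\in\mathcal N$ have $\Lambda=0$. Denote by $(x_*,y_*,z_*)$ the limit of $(x,y,z)$ along its solution. Then $y_*,z_*>0$.*

*Moreover, let $p_j\to p$ and $\tau_j\to\infty$. Suppose that the $j$-th solution is monotone up to $\tau_j$, and that $h_j(\tau_j)\ge-1+\eta$ for a fixed $\eta>0$. Then $(x_j,y_j,z_j)(\tau_j)\to(x_*,y_*,z_*)$.*

For $\tau\ge0$, monotonicity gives $a^{-2}\asymp b^{-2}\asymp S$, uniformly in $j$. We write (3.4) as

$$\big(V(P_y+P_z)\big)^{\boldsymbol\cdot}=\Gamma\,D\,(a\Theta)^{-2}.\tag{4.3}$$

Along the solution of $p$, Lemma 3.2(3) shows that $D\to\infty$, and that $\int_0^\tau D(a\Theta)^{-2}d\tau\asymp D$ for large $\tau$. Let $\Gamma_*$ be the limit of $\Gamma$.

If $\Gamma_*<0$, then $P_y+P_z$ becomes negative. If $\Gamma_*>0$, then $P_y+P_z\gtrsim\Theta$, so $z\to0$, which gives $\Gamma_*<0$. Hence $\Gamma_*=0$. Since $y_*>0$, it follows that $z_*>0$.

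Suppose now that $\Gamma_j(\tau_j)\le-2\varepsilon<0$ along a subsequence. Then $\Gamma_j\le-\varepsilon$ on an interval of fixed length ending at $\tau_j$. By Lemma 3.2(3), this interval contributes at most $-\varepsilon_1D_j(\tau_j)$ to the integral of (4.3), where $\varepsilon_1>0$ is fixed.

Given $\varepsilon_2>0$, choose $\tau'$ with $\Gamma(\tau')<\varepsilon_2$. For large $j$, we have $\Gamma_j<\varepsilon_2$ on $[\tau',\tau_j]$. Lemma 3.2(3) then gives

$$0\le V(P_y+P_z)\big|_{\tau_j}\le C(\tau')+(C\varepsilon_2-\varepsilon_1)D_j(\tau_j),$$

with $C$ independent of $\varepsilon_2$. The same lemma shows that $D_j(\tau_j)\gtrsim\max_{\tau\le\tau_j}D_j\to\infty$. For small $\varepsilon_2$ we have a contradiction.

So every limit point of $(x_j,y_j,z_j)(\tau_j)$ satisfies $\Gamma\ge0$. By monotonicity it also satisfies $x\ge x_*$, $y\ge y_*$ and $z\le z_*$. Since $\Gamma$ is strictly decreasing in $x$ and $y$, and strictly increasing in $z$, this limit point is $(x_*,y_*,z_*)$.

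**Claim 6.** *A parameter $p$ with $x_0=0$ and $\gamma>0$ has a neighborhood which misses $\mathcal X^-$.*

Here $x\equiv0$, so Claim 1 settles the case $p\in\mathcal E$. If $p\in\mathcal N$ and $\Lambda>0$, then $VP_x$ is positive and increasing, and we argue as in Claim 2.

There remains the case $p\in\mathcal N$, $\Lambda=0$. By Claim 3, $l\ge1$. Suppose that $p_j\in\mathcal X^-$ and $p_j\to p$. By Claim 1, the $j$-th solution is still monotone at the time $\tau_j$ when $x_j=1/(4m+6)$. Clearly $\tau_j\to\infty$. Since $x_*=0$, Claim 5 shows that $h_j(\tau_j)\to-1$.

Before $\tau_j$ we have $B\ge1$. Hence, on $[0,\tau_j]$ and uniformly in $j$,

$$2D\ge VP_x\gtrsim\int_0^t\frac V{b^2}\,dt\gtrsim\int_0^tVS\,dt\ge\max_{[0,t]}D .$$

So $P_x\gtrsim\Theta$, and $D$ never falls below a fixed fraction of its earlier maximum. By (3.7), the integral of $s$ over $\{h_j\le-1/2,\ \tau\le\tau_j\}$ is therefore bounded.

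The length of this interval tends to infinity, because $|\dot h|\le1-h^2$. So for large $j$, the function $P_x$ is locked somewhere on it. This contradicts $p_j\in\mathcal X^-$.

**Claim 7.** *A parameter $p$ with $\Lambda=0$ and $x_0,\gamma>0$ is not a limit of parameters in $\mathcal N\cap\{\Lambda>0\}$.*

Suppose that $p_j\to p$ is such a sequence. Then $p\in\mathcal N$ by Claim 1, and $l\ge1$ by Claim 3. The time at which $h_j=0$ tends to infinity.

Consider $\tau$-intervals of any fixed length centered at this time. On them, Claim 5 shows that $x_j,y_j,z_j$ converge uniformly to positive constants. Since all derivatives are bounded, $P_x/\Theta$, $P_y/\Theta$, $P_z/\Theta$ and their derivatives tend to $0$. Also $(b\Theta)^{-2}\gtrsim1$ there.

By (3.7), the four quantities $b^2r_i$ therefore have a common limit $\lambda$. Denoting the limits of $T,U,W$ by the same letters, we have $W=U$ and $\lambda=T+U$.

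Rescale the metrics so that $\Lambda=N$. Translate $t$ so that $H(\pi/2)=0$, and normalize $V(\pi/2)=1$. Then $H'=-H^2/N-N+o(1)$. Using (2.5) as well, we get, uniformly on compact subsets of $(0,\pi)$,

$$H\to N\cot t,\qquad V\to\sin^Nt,\qquad b^2\to\frac{\lambda}{N-1}\sin^2t .\tag{4.4}$$

Consider the positive functions

$$\Phi=V\big(T^{1/4}P_y+U^{1/4}P_z\big),$$

where $T,U$ are the limiting constants. The inequality between the arithmetic and geometric means gives

$$T^{1/4}(2T-4U)+4U^{5/4}\ge\lambda T^{1/4},\qquad 4T^{5/4}+U^{1/4}(2U-4T)\ge\lambda U^{1/4}.$$

So (4.1) yields, uniformly on compact subsets,

$$\Big(\frac{b^2\Phi'}V\Big)'\le-\big(\lambda-o(1)\big)\frac{\Phi}{V}.$$

Let $\psi\in C_c^\infty(0,\pi)$. Multiplying by $\psi^2/\Phi$ and integrating by parts, we get

$$\big(\lambda-o(1)\big)\int\frac{\psi^2}V\,dt\le\int\frac{b^2\Phi'}V\Big(\frac{\psi^2}\Phi\Big)'dt\le\int\frac{b^2(\psi')^2}V\,dt .$$

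By (4.4), in the limit,

$$(N-1)\int_0^\pi\psi^2\sin^{-N}t\,dt\le\int_0^\pi(\psi')^2\sin^{2-N}t\,dt .$$

Since $N>3$, a cutoff argument extends this inequality to $\psi=\sin^{N-2}t$. For that function the two sides are $N-1$ and $N-2$ times $\int_0^\pi\sin^{N-4}t\,dt$, respectively. This contradiction proves the claim.

*End of the proof of Theorem 4.1.* Assume first that $l\ge1$. Using compactness, we choose three small positive numbers, in the following order.

- By Claims 2 and 4, choose $\gamma_0$ so that the slice $\{\gamma=\gamma_0\}$ misses $\mathcal Y^-$ where $\kappa\le1/2$, and misses $\mathcal Z^-$ where $\kappa\ge1/2$. We also require its edge $\{\Lambda=0\}$ to lie in $\mathcal E\setminus\mathcal Y^+$.
- By Claim 6, choose $\varepsilon$ so that $\{x_0=\varepsilon,\ \gamma\ge\gamma_0\}$ misses $\mathcal X^-$.
- By Claims 1 and 7, choose $\Lambda_0$ so that $\{\Lambda=\Lambda_0,\ x_0\ge\varepsilon,\ \gamma\ge\gamma_0\}$ misses $\mathcal N$, and its edge $\{\gamma=\gamma_0\}$ misses $\mathcal Y^+$.

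Consider the prism

$$\mathcal P_0=\{p\in\mathcal P:\ x_0\ge\varepsilon,\ \gamma\ge\gamma_0,\ \Lambda\ge\Lambda_0\}.$$

It is the product of an interval and a triangle. Map the cube $[-1,1]^3$ continuously into it, sending the faces as in Table 1. The face $\zeta_2=-1$ is collapsed onto an edge. We pull back all our sets to the cube, keeping their names.

| Face | is mapped into | and misses |
|---|---|---|
| $\zeta_1=-1$ | $x_0=1/(m+1)$ | $\mathcal X^+$ |
| $\zeta_1=+1$ | $x_0=\varepsilon$ | $\mathcal X^-$ |
| $\zeta_2=-1$ | $\gamma=\gamma_0,\ \Lambda=\Lambda_0$ | $\mathcal Y^+$ |
| $\zeta_2=+1$ | $\gamma=\gamma_0,\ \kappa\le1/2$ | $\mathcal Y^-$ |
| $\zeta_3=-1$ | $\kappa=0$ or $\Lambda=\Lambda_0$ | $\mathcal N$ |
| $\zeta_3=+1$ | $\gamma=\gamma_0,\ \kappa\ge1/2$ | $\mathcal Z^-$ |

**Table 1**

We claim that $\mathcal N$ meets the closure of $\mathcal Z^-$. If not, the compact set $\mathcal N$, possibly empty, has an open neighborhood $\mathcal O$ whose closure misses both $\mathcal Z^-$ and the face $\zeta_3=-1$. By Claim 1, the sets

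$$A_1^\pm=\mathcal X^\pm\setminus\mathcal O,\qquad A_2^\pm=\mathcal Y^\pm\setminus\mathcal O,\qquad A_3^-=\mathcal Z^-\setminus\mathcal O,\qquad A_3^+=\overline{\mathcal O}$$

satisfy the hypotheses of Lemma 4.2. But they cover the cube, which is a contradiction.

So some $p\in\mathcal N\cap\mathcal P_0$ is a limit of points of $\mathcal Z^-$. If $P_z$ were ever locked along its solution, then by Lemma 3.2(1) a neighborhood of $p$ would miss $\mathcal Z^-$. Hence $p$ satisfies the hypotheses of Theorem 3.4.

Now let $l=0$. Choose $\gamma_0$ by Claim 2 and $\varepsilon$ by Claim 6, and consider the rectangle $\{x_0\ge\varepsilon,\ \gamma\ge\gamma_0\}$. Using Claim 3 as well, its sides $x_0=1/(m+1)$, $x_0=\varepsilon$, $\Lambda=0$ and $\gamma=\gamma_0$ miss $\mathcal X^+$, $\mathcal X^-$, $\mathcal Y^+$ and $\mathcal Y^-$ respectively. By Claim 1 and Lemma 4.2, the rectangle is not contained in $\mathcal E$. So it contains a point of $\mathcal N$, and this point has $\Lambda>0$ by Claim 3. ∎

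*Proof of the Main Theorem.* Put $l=n-2m-2$. Theorems 3.4 and 4.1 give a real analytic, $G$-invariant, Hermitian Einstein metric $g_m$ with $\Lambda>0$ and $0<x_0<1/(m+1)$.

The orbit $\mathbb{CP}^{2m+1}$ is totally geodesic, being a component of the fixed point set of the center of $\mathrm U_{l+1}$. Its two Ricci eigenvalues differ by

$$4\gamma(1-x_0)\big(1-(m+1)x_0\big)\neq0,$$

so it is not Einstein. All closed connected totally geodesic submanifolds of the Fubini–Study metric are Einstein. Hence $g_m$ is not isometric to a multiple of that metric. By the uniqueness of the Kähler–Einstein metric on $\mathbb{CP}^n$, it is not Kähler.

A compact connected Lie group acting effectively and transitively on $\mathbb{CP}^n$ is locally isomorphic to $\mathrm{SU}_{n+1}$ or, for odd $n$, to $\mathrm{Sp}_{(n+1)/2}$ (see [On], [Zi]). The first preserves only Fubini–Study metrics. The second has rank $m+(l+3)/2$, which is smaller than the rank $m+l+2$ of $G$. Since $G$ acts with finite kernel, $g_m$ is not homogeneous.

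It follows that the identity component of the isometry group of $g_m$ has the same orbits as $G$. Exactly one of its two singular orbits is not Einstein, and that orbit has dimension $4m+2$. So $m$ is determined by the homothety class of $g_m$. ∎
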